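\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem{cond}[thm]{Condition}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}

\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\IBr}{\mathrm{IBr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bG}{\mathbf G}
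\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bC}{\mathbf C}

\title{\bf Non-Schur classes and the growth of\\ Hochschild cohomology of blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a $p$-block of a finite group whose defect groups have rank $r\geq1$. We prove that $\dim\HH^n(B)$ lies between two positive multiples of $n^{r-1}$ for every $n\geq1$. In particular, the Hochschild cohomology of $B$ has no gaps. The proof bounds all degrees from below by one invariant, which counts certain conjugacy classes. We reduce the positivity of this invariant to an equivariant condition on quasi-simple groups, and verify that condition for all primes.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group, $k$ an algebraically closed field of characteristic $p$, and $B$ a block of $kG$ with defect group $D\neq1$. Let $r$ be the largest rank of an elementary abelian subgroup of $D$. The Hochschild cohomology $\HH^*(B)$ is finitely generated of Krull dimension $r$. Hence $\dim\HH^n(B)=O(n^{r-1})$, and this rate is attained along some arithmetic progression. Upper bounds in terms of the defect alone were given by Kessar and Linckelmann \cite{KL11}.

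Finite generation gives no lower bound in a prescribed degree, and for group cohomology there is none. For example, if $p$ is odd, then $H^n(\mathsf S_p\times\mathsf S_p,k)=0$ whenever $n\equiv1\pmod{2p-2}$. We consider whether blocks behave better.

\begin{que}\label{que}
Is $\HH^n(B)\neq0$ for every $n$? Does its dimension grow like $n^{r-1}$ through all degrees?
\end{que}

For $n=1$ the first part is a question of Linckelmann \cite{Lin18}. We do not know a source for the formulation in all degrees, and the earlier work known to us concerns degree one. Fleischmann, Janiszczak and Lempken \cite{FJL93} showed that $\HH^1(kG)\neq0$ when $p$ divides $|G|$. Todea \cite{Tod23} and Murphy \cite{Mur22} treated classes of blocks and twisted group algebras, and Serwene and Todea \cite{ST25} gave a reduction theorem. Antrobus, Briggs and Rubio y Degrassi \cite{ABR26} settled, among other cases, the blocks of maximal defect for $p>5$. Blocks of simple groups are studied in \cite{ARW26}, and minimal counterexamples in \cite{Ant26}. Degree two follows from degree one by universal coefficients. For an arbitrary $n\geq3$ we know of no earlier answer, even for the whole algebra $kG$.

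Our main result answers both parts of Question \ref{que}.

\begin{theoA}\label{A}
Let $B$ be a block of a finite group whose defect groups have rank $r\geq1$. There are constants $\kappa_1,\kappa_2>0$, depending on $B$, such that
\[\kappa_1n^{r-1}\leq\dim_k\HH^n(B)\leq\kappa_2n^{r-1}\qquad\text{for every }n\geq1.\]
\end{theoA}

Thus $\HH^*(B)$ vanishes in no degree. Moreover, if its dimension is bounded on some infinite set of degrees, then $D$ is cyclic or generalised quaternion.

In the remainder of this introduction we describe the proof. Following \cite{FJL93}, call $y\in G$ \emph{non-Schur} if its $p$-part $y_p$ lies outside the derived subgroup $C_G(y)'$, and \emph{Schur} otherwise. Let $\cN(G)\subseteq Z(kG)$ be the span of the non-Schur class sums, and put
\[\cN(B)=\cN(G)\cap Z(B),\qquad\nu(B)=\dim\cN(B).\]
Call a $B$-subsection $(u,c)$ \emph{non-Schur} if $u\notin Q'$ for a defect group $Q$ of the block $c$ of $C_G(u)$. As usual, $k(B)$ and $l(B)$ are the numbers of irreducible ordinary and Brauer characters of $B$.

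\begin{theoA}\label{B}
For every block $B$ and every $n\geq1$ we have
\[\dim_k\HH^n(B)\geq\nu(B)\geq\sum_{(u,c)}l(c),\]
where $(u,c)$ runs over the classes of non-Schur $B$-subsections. In particular, if $B$ has abelian defect groups, then $\dim_k\HH^n(B)\geq k(B)-l(B)$ for every $n\geq1$.
\end{theoA}

Non-Schur elements were used in degree one, through the Batalin--Vilkovisky operator, in \cite{ABR26}. The new point in Theorem \ref{B} is that they prevent Connes' periodicity operator from being surjective in \emph{any} even degree. The growth in Theorem \ref{A} comes from applying this to the centraliser of an elementary abelian subgroup of rank $r$.

It remains to show that $\nu(B)>0$. Here our strategy parallels the work of Feng, Mart\'inez and Rossi \cite{FMR25} on Alperin's lower bound. They observe that an inequality can be reduced to quasi-simple groups at the cost of an equivariant injection only, by passing to the central extension attached to a modular character triple. For $\nu$ the cost is a single invariant vector in $\cN(b)$, for each block $b$ of a quasi-simple group (Condition \ref{cond}).

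\begin{theoA}\label{C}
Suppose that Condition \ref{cond} holds for all quasi-simple groups with centre of $p'$-order. Then $\nu(B)>0$ for every $p$-block $B$ of positive defect of every finite group.
\end{theoA}

\begin{theoA}\label{D}
Condition \ref{cond} holds for every prime $p$ and every quasi-simple group with centre of $p'$-order.
\end{theoA}

Theorems \ref{C} and \ref{D} depend on the classification of finite simple groups. Theorem \ref{D} also uses published tables of blocks and characters, and we state what is taken from them where it is needed.

Section \ref{sec:bound} contains the proof of Theorem \ref{B}, and Section \ref{sec:growth} the growth estimate. The reduction is carried out in Section \ref{sec:red}. Groups of Lie type are treated in Section \ref{sec:Lie}, the remaining quasi-simple groups in Section \ref{sec:ver}, and Theorem \ref{A} is deduced in Section \ref{sec:end}.

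\section{Non-Schur classes and proof of Theorem \ref{B}}\label{sec:bound}

Our reference for blocks is \cite{Nav98}. Let $\cO$ be a complete discrete valuation ring of characteristic zero with maximal ideal $\fp$, residue field $k$ and enough roots of unity. We write $e_B$ for the identity of $B$ and $\hat B$ for the corresponding block of $\cO G$. By block orthogonality, multiplication by $e_B$ respects the decomposition into $p$-sections, both on $Z(kG)$ and on $\HH_0(\cO G)=\bigoplus_y\cO[y]$. Here $y$ runs over class representatives.

By transfer, $y$ is non-Schur if and only if $y_p\notin Q'$ for a Sylow $p$-subgroup $Q$ of $C_G(y)$. If the image of $y$ under a homomorphism is non-Schur, then so is $y$. The converse holds for a surjection with central kernel of $p'$-order.

\subsection{The periodicity operator}

For an $\cO$-algebra $A$, Connes' exact sequence contains the terms
\[\HC_{2j}(A)\xrightarrow{\ \sigma\ }\HC_{2j-2}(A)\longrightarrow\HH_{2j-1}(A).\]
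Let $\Gamma_j(A)$ be the image of $\sigma^j$ in $\HC_0(A)=\HH_0(A)$. Then
\[M_j(A)=\Gamma_{j-1}(A)/\Gamma_j(A)\qquad(j\geq1)\]
is a subquotient of $\HH_{2j-1}(A)$. These constructions are natural in $A$ and commute with direct products. In particular $\Gamma_j(\hat B)=e_B\Gamma_j(\cO G)$.

\begin{lem}\label{lem:lattices}
There are powers $o_j(y)$ of $p$ such that $\Gamma_j(\cO G)=\bigoplus_yo_j(y)\cO[y]$. They satisfy:
\begin{enumerate}
\item[(i)] $o_0(y)=1$, and $o_1(y)$ is the order of $y_p$ modulo $C_G(y)'$;
\item[(ii)] $o_1(y)\,o_{j-1}(y)$ divides $o_j(y)$ for all $j\geq1$;
\item[(iii)] $o_j(y)=1$ for all $j$ if $y$ is $p$-regular.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Bur85} (see also \cite[Ch.~7]{Lod98}), $\HC_*(\cO G)$ is the homology of the Borel construction for the circle acting on the free loop space of $BG$, and Connes' sequence is its Gysin sequence. There is one component $X_y$ for each class. Over it lies a circle bundle $BC_G(y)\to X_y$ whose fibre represents $y\in\pi_1(BC_G(y))$, and $\sigma$ is the cap product with the Euler class $t$.

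Hence $\Gamma_j(\cO G)$ is the direct sum of the modules $\langle t^j,H_{2j}(X_y;\cO)\rangle[y]$. These are non-zero, since $\HH_n(\cO G)$ is torsion for $n>0$. As $t$ is an integral class, they have the stated form. Part (i) follows from the exactness of $H_2(X_y)\to H_0(X_y)\to H_1(C_G(y))$.

All values of $t$ on $H_2(X_y;\cO)$ are divisible by $o_1(y)$. By universal coefficients there is $t'\in H^2(X_y;\cO)$ such that $t-o_1(y)t'$ is torsion. For $\xi\in H_{2j}(X_y;\cO)$ we get
\[\langle t^j,\xi\rangle=o_1(y)\,\langle t^{j-1},t'\cap\xi\rangle\in o_1(y)\,o_{j-1}(y)\,\cO,\]
which is (ii). If $y$ is $p$-regular, then $\cO\langle y\rangle$ is separable, so $\sigma$ is surjective for this algebra. Naturality gives (iii).
\end{proof}

\begin{pro}\label{pro:bound}
We have $\cN(B)=e_B\cN(G)$. For each $j\geq1$ the module $M_j(\hat B)$ needs at least $\nu(B)$ generators, and $\dim\HH^n(B)\geq\nu(B)$ for each $n\geq1$.
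\end{pro}

\begin{proof}
The space $V_j=k\otimes M_j(\cO G)$ has the basis $o_{j-1}(y)[y]$, where $y$ runs over the set $I_j$ of classes with $o_j(y)\neq o_{j-1}(y)$. Also $e_BV_j=k\otimes M_j(\hat B)$. By Lemma \ref{lem:lattices}, $I_1$ is the set of non-Schur classes and $I_1\subseteq I_j$. The symmetrising form makes $Z(kG)$ dual to $\HH_0(kG)$, with $e_B$ self-adjoint, and makes $\cN(G)$ dual to the quotient $V_1$. So $\cN(G)$ is stable under $e_B$, and $\nu(B)=\dim e_BV_1$.

Let $(a_{xy})$ be the matrix of $e_B$ on $\HH_0(\cO G)$. Since each $\Gamma_i(\cO G)$ is stable,
\[a_{xy}\in\frac{o_i(x)}{o_i(y)}\,\cO\qquad\text{for all }i\geq0.\]
Say that $x$ and $y$ have the same type if $o_i(x)=o_i(y)$ for all $i$. A cyclic product $a_{y_1y_2}a_{y_2y_3}\cdots a_{y_sy_1}$ lies in $\fp$ unless all its indices have the same type.

Now $I_j$ is a union of types. The characteristic polynomial of $e_B$ on $V_j$ is the reduction of that of the principal submatrix on $I_j$. It is therefore a product, over the types in $I_j$, of polynomials that do not depend on $j$. The multiplicity of the root $1$ is $\dim e_BV_j$. As $I_1\subseteq I_j$, we obtain $\dim e_BV_j\geq\nu(B)$.

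Since $\cO$ is a principal ideal domain, the torsion module $\HH_{2j-1}(\hat B)$ also needs at least $\nu(B)$ generators. The natural exact sequence
\begin{equation}\label{eq:uc}
0\to k\otimes\HH_n(\hat B)\to\HH_n(B)\to\mathrm{Tor}_1^{\cO}(k,\HH_{n-1}(\hat B))\to0
\end{equation}
gives $\dim\HH_n(B)\geq\nu(B)$ for $n=2j-1$ and $n=2j$. Finally, $\HH^n(B)$ is dual to $\HH_n(B)$ because $B$ is symmetric.
\end{proof}

We also need an equivariant form of this result.

\begin{lem}\label{lem:equiv}
Let $G\unlhd H$, where $S=H/G$ is a $p'$-group stabilising $B$. Suppose that $S$ permutes freely the classes of $G$ meeting $D\setminus\{1\}$. If $\nu(B)>0$, then $\HH^n(B)^S\neq0$ for all $n\geq1$.
\end{lem}

\begin{proof}
The non-zero module $M_j(\hat B)$ is a direct sum over $p$-sections. The trivial section contributes nothing, by Lemma \ref{lem:lattices}(iii). Neither does a section missing $D$, since the characters of $B$ vanish on it. The other summands are permuted freely, so $M_j(\hat B)^S\neq0$. Taking $S$-invariants is exact, so $\HH_{2j-1}(\hat B)^S\neq0$. We conclude by \eqref{eq:uc} and duality.
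\end{proof}

\subsection{Subsections}

For $z\in Z(kG)$ and a $p$-element $u$, let $z_u$ be the part of $z$ supported on the elements with $p$-part exactly $u$. Applying the Brauer homomorphism and block orthogonality in $C_G(u)$, we get
\begin{equation}\label{eq:sec}
(ze_B)_u=z_u\,\Br_u(e_B).
\end{equation}
For a block $c$, let $V(c)$ be the space of elements of $Z(c)$ supported on $p$-regular elements. It contains $e_c$ and has dimension $l(c)$. If $(u,c)$ is a $B$-subsection and $v\in V(c)$, then $\Tr_{C_G(u)}^G(uv)$ has $u$-part $uv$, and it lies in $Z(B)$ by \eqref{eq:sec}.

\begin{proof}[Proof of Theorem \ref{B}]
The first inequality is Proposition \ref{pro:bound}. Let $(u,c)$ be a non-Schur subsection, $Q$ a defect group of $c$, and $v\in V(c)$. If $s$ is in the support of $v$, then a Sylow $p$-subgroup of $C_G(us)=C_{C_G(u)}(s)$ is $C_G(u)$-conjugate into $Q$. Hence $us$ is non-Schur, and $\Tr_{C_G(u)}^G(uv)\in\cN(B)$. The subspaces obtained from non-conjugate subsections are independent, as their $u$-parts show. This gives the second inequality.

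If $D$ is abelian, then every subsection with $u\neq1$ is non-Schur. The sum is then $k(B)-l(B)$ by Brauer's formula.
\end{proof}

The same argument shows that
\begin{equation}\label{eq:zB}
z_B=\sum_{(u,c)\text{ non-Schur}}ue_c
\end{equation}
is an element of $\cN(B)$ fixed by $\Aut(G)_B$. It is non-zero if $B$ has a non-Schur subsection.

\begin{lem}\label{lem:sub}
Let $B$ have defect group $D$ and fusion system $\cF$.
\begin{enumerate}
\item[(i)] $B$ has a non-Schur subsection if and only if there is $u\in D$ such that $v\notin C_D(v)'$ for all $\cF$-conjugates $v$ of $u$. This holds if $D$ contains a non-Schur element of $G$, or if $\exp D>\exp D'$.
\item[(ii)] Let $Z$ be a central $p$-subgroup of $G$. If the block of $G/Z$ dominated by $B$ has a non-Schur subsection, then so has $B$.
\item[(iii)] Let $B$ cover a block $b$ of $N\unlhd G$. Then multiplication by $e_B$ is injective on $b$. If $D\leq N$ and $b$ has a non-Schur subsection, then so has $B$.
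\end{enumerate}
\end{lem}

\begin{proof}
If $u$ is fully $\cF$-centralised, then its block has defect group $C_D(u)$. For any conjugate $v$ of $u$, some morphism $C_D(v)\to C_D(u)$ maps $v$ to $u$. This gives (i). Part (ii) follows, since the dominated block has fusion system $\cF/Z$ (see \cite[Ch.~1]{Sam14}).

For (iii), the left $kN$-module $B$ is projective and has every simple $b$-module as a quotient. So $b$ acts faithfully on it. Let $z$ be the sum of the elements $z_{b'}$ over the $G$-conjugates $b'$ of $b$. Then $ze_Be_b=z_be_B\neq0$. By \eqref{eq:sec} there is a $B$-subsection $(u,C)$ such that $C$ covers a block $c$ of $C_N(u)$ with $(u,c)$ non-Schur. The defect groups of $C$ lie in $N$, so they are defect groups of $C_G(u)$-conjugates of $c$. Hence $(u,C)$ is non-Schur.
\end{proof}

\section{Growth in every degree}\label{sec:growth}

We identify $\HH^*(B)$ with $H^*(G,B)$, where $G$ acts by conjugation. We use two standard results on the cohomology of a finite group $Q$.
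\begin{itemize}
\item A class that restricts to zero on every elementary abelian $p$-subgroup is nilpotent \cite{Qui71}.
\item Homogeneous classes that restrict to a regular sequence on a central elementary abelian $p$-subgroup form a regular sequence in $H^*(Q,k)$ \cite{Duf81,BH93}.
\end{itemize}

\begin{thm}\label{thm:growth}
Let $E\leq D$ be elementary abelian of the maximal rank $r\geq1$, and let $(E,b)$ be a $B$-Brauer pair. If $\nu(b)>0$, then there is $\kappa>0$ such that $\dim\HH^n(B)\geq\kappa n^{r-1}$ for all large $n$.
\end{thm}

\begin{proof}
Put $C=C_G(E)$, $W=N_G(E,b)/C$ and $Y=H^*(C,b)$. Let $S\leq W$ be the subgroup acting on $E$ by scalars, and let $Q$ be a defect group of $b$. Then $E\leq Z(Q)$, and by maximality every element of order $p$ in $Q$ lies in $E$. An element of $S$ fixing the $C$-class of some $u\in Q\setminus\{1\}$ therefore fixes a non-trivial element of $E$, and so is trivial. By Lemma \ref{lem:equiv},
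\begin{equation}\label{eq:Sinv}
(Y^a)^S\neq0\qquad\text{for all }a\geq1.
\end{equation}

\emph{Step 1: a polynomial ring acting on $Y$.} Since $e_b$ is a relative trace from $Q$, restriction embeds $Y$ in $H^*(Q,b)$. Now $b$ is a permutation $kQ$-module on which $E$ acts trivially. So $H^*(Q,b)=\bigoplus_iH^*(Q_i,k)$ for certain subgroups $E\leq Q_i\leq Q$.

Let $q=|C:E|_p$ and $\hat E=\mathrm{Hom}(E,\mathbb C^\times)$. For $\lambda\in\hat E$, let $x_\lambda\in H^2(E,k)$ be its first Chern class, and let $\zeta_\lambda\in H^{2q}(C,k)$ be the $q$-th Chern class of $\Ind_E^C\lambda$. Then $\zeta_\lambda$ restricts to $\binom{|C:E|}{q}x_\lambda^q$ on $E$, and the binomial coefficient is prime to $p$. Hence $\zeta_{\lambda\mu}-\zeta_\lambda-\zeta_\mu$ is nilpotent on $Q$. For a large power $q'$ of $p$, the restriction of $\zeta_\lambda^{q'}$ to $Q$ is therefore additive in $\lambda$.

This defines a $W$-equivariant action on $Y$ of the symmetric algebra $P$ of $k\otimes\hat E$, with generators in degree $d=2qq'$. Each $H^*(Q_i,k)$ is free over $P$, by the result on regular sequences. So $Y$ is a graded submodule of a free $P$-module.

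\emph{Step 2: traces.} Choose a multiple $N$ of $d(p-1)$ such that $P^W$ contains $r$ algebraically independent elements of degree $N$. Suitable powers of the Dickson invariants will do. Fix $1\leq a\leq N$ and, by \eqref{eq:Sinv}, an element $0\neq z\in(Y^a)^S$. We claim that
\[\Tr_W(gz)=\sum_{w\in W}w(g)w(z)\neq0\]
for some homogeneous $g\in P$ of degree divisible by $N$.

Suppose not, and take a $P$-linear map $\ell\colon Y\to P$ with $\ell(z)\neq0$. The $p'$-group $S$ fixes $z$ and every such $g$. Hence $\sum_{w\in W/S}w(g)\ell(wz)=0$. Every element of the field $P_0$ of homogeneous fractions of degree zero has the form $g/g_0$, with $g_0\in P^W$ of degree divisible by $N$. So
\[\sum_{w\in W/S}w(t)\,\ell(wz)=0\qquad\text{for all }t\in P_0.\]
But $W/S$ acts faithfully on $P_0$, so this contradicts Dedekind's lemma. The claim follows.

The multiples of $\Tr_W(gz)$ by $P^W$ lie in $\Tr_W(Y)$, and $Y$ is torsion-free. Letting $a$ vary, we find $\kappa'>0$ with $\dim\Tr_W(Y^n)\geq\kappa'n^{r-1}$ for all large $n$.

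\emph{Step 3: transfer to $G$.} Let $f\in H^*(C,k)$ be the Euler class of $\bigoplus_{\lambda\neq1}\Ind_E^C\lambda$. It is $N_G(E)$-invariant. Its restriction to $E$ is a non-zero polynomial in the $x_\lambda$, so multiplication by $f$ is injective on $Y$. If $U\leq C$ does not contain $E$, then some $\lambda\neq1$ is trivial on $U\cap E$. The representation then has a non-zero $U$-fixed vector, and $f$ restricts to zero on $U$.

Let $\iota\colon b\to B$ be multiplication by $e_B$. Let $\rho\colon B\to b$ be the projection onto $kC$ followed by multiplication by $e_b$. Both are maps of $kC$-modules. For $z\in Y$, expand $\res_Q^G\tr_C^G\iota_*(fz)$ by the Mackey formula. The term of $QgC$ vanishes unless ${}^gE\leq Q$, that is, unless $g\in N_G(E)$. For such $g$, the map $\rho\circ{}^g\iota$ is multiplication by $e_b\Br_E(e_B)=e_b$ on ${}^gb$. It is the identity if $g$ stabilises $b$, and zero otherwise. Thus
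\[\rho_*\res_Q^G\tr_C^G\iota_*(fz)=\res_Q^C\bigl(f\,\Tr_W(z)\bigr).\]
It follows that $\dim\HH^{n+\deg f}(B)\geq\dim\Tr_W(Y^n)$, and Step 2 completes the proof.
\end{proof}

\section{The reduction and proof of Theorem \ref{C}}\label{sec:red}

Let $L$ be a quasi-simple group with centre of $p'$-order.

\begin{cond}\label{cond}
Let $b$ be a block of $L$ of positive defect, and let $\Inn(L)\leq A\leq\Aut(L)_b$ with $|A:\Inn(L)|$ prime to $p$. Then $A$ fixes a non-zero element of $\cN(b)$.
\end{cond}

By \eqref{eq:zB}, this holds for every block with a non-Schur subsection.

We identify $Z(kG)$ with the $k$-valued class functions, extended to linear forms on $kG$. Then $\cN(G)$ consists of the functions vanishing on the Schur elements, and relative traces correspond to induction. For $H\leq G$ we have
\begin{equation}\label{eq:ind}
\Ind_H^G\cN(H)\subseteq\cN(G).
\end{equation}
Indeed, the trace of the class sum of $h\in H$ is $|C_G(h):C_H(h)|$ times its class sum in $G$. If this index is prime to $p$, then the two centralisers share a Sylow $p$-subgroup.

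The next lemma is the analogue for $\nu$ of \cite[Lemma 2.5]{FMR25}.

\begin{lem}\label{lem:cliff}
Let $N\unlhd G$ with $D\not\leq N$. There are a central extension $X$ of a subgroup of $G/N$ by a cyclic $p'$-group, and a block $\bar B$ of $X$ of positive defect, such that $\nu(B)\geq\nu(\bar B)$.
\end{lem}

\begin{proof}
Take $\varphi\in\IBr(B)$ of height zero and $\vartheta\in\IBr(N)$ below it. Let $H=G_\vartheta$, and let $\psi\in\IBr(H)$ be the Clifford correspondent of $\varphi$. There is a central extension $\hat H$ of $H$ by a cyclic $p'$-group, with a normal subgroup $N_0$ mapping isomorphically onto $N$, such that $\vartheta$ extends to a representation $\rho$ of $\hat H$ on a space $V$ (see \cite[Ch.~8]{Nav98}).

Put $X=\hat H/N_0$. By Gallagher's theorem, $\psi$ is the product of the Brauer character of $\rho$ with some $\omega\in\IBr(X)$. Let $\bar B$ be the block of $\omega$. We have $\varphi(1)=|G:H|\vartheta(1)\omega(1)$, and $|N:D\cap N|_p$ divides $\vartheta(1)$. Hence $\omega(1)_p\leq|X|_p/|D:D\cap N|$, so $\bar B$ has positive defect.

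For $h\in H$ choose a lift $\hat h$. The element $\rho(\hat h)\otimes\hat hN_0e_{\bar B}$ does not depend on the lift, and this defines a surjection $kH\to\mathrm{End}(V)\otimes\bar B$. Inducing the bimodule $V\otimes\bar B$ to $G$ gives a homomorphism
\[\pi\colon kG\to\mathrm{Mat}_m(\bar B),\qquad m=|G:H|\vartheta(1).\]
It is surjective, because the $|G:H|$ conjugates of $V$ are pairwise non-isomorphic simple $kN$-modules. Its target is indecomposable and has a module affording $\varphi$. Thus $\pi(e_B)=1$.

Therefore $f\mapsto f\circ\tr\circ\pi$ embeds $Z(\bar B)$ in $Z(B)$. The image of $f$ is induced from the class function
\[h\longmapsto\tr\rho(\hat h)\cdot f(\hat hN_0)\]
on $H$. If $f\in\cN(\bar B)$ and this value is non-zero, then $\hat hN_0$ is non-Schur, and hence so are $\hat h$ and $h$. Now apply \eqref{eq:ind}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose a counterexample with $|G:Z|$ minimal, where $Z=O_{p'}(Z(G))$. By Theorem \ref{B}, $D$ is non-abelian.

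Every block of a normal subgroup covered by $B$ is $G$-stable. Otherwise, let $B_1$ be the Fong--Reynolds correspondent of $B$ in its stabiliser. The relative trace embeds $Z(B_1)$ in $Z(B)$, so $\nu(B)\geq\nu(B_1)>0$ by \eqref{eq:ind} and minimality. Also, by Lemma \ref{lem:cliff} and minimality, every normal subgroup properly containing $Z$ contains $D$.

Let $N/Z$ be a minimal normal subgroup of $G/Z$. It contains a copy of $D$, so it is non-abelian, and its centraliser in $G/Z$ is trivial. Thus $N=ZL_1\cdots L_t$, where the $L_i$ are quasi-simple groups with centres of $p'$-order, permuted transitively by $G$. Let $b$ and $b_i$ be the blocks of $N$ and $L_i$ covered by $B$. Then $b$ has defect group $D$, and each $b_i$ has defect group $D\cap L_i\neq1$.

We claim that $G/N$ is a $p'$-group. We use two facts from \cite[Thm.~15.1]{Alp86} about a stable block of a normal subgroup. Some block covering it has a defect group that maps onto a Sylow $p$-subgroup of the quotient. Moreover, the covering block is unique if the normal subgroup contains the centraliser of a defect group. It is also unique if the quotient is a $p$-group.

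Let $M$ be the kernel of the action of $G$ on $\{L_1,\dots,L_t\}$. By Schreier's conjecture $M/N$ is solvable. Since $D\leq N$, the facts just recalled show that no chief factor of $G$ between $N$ and $M$ is a $p$-group. Since $C_G(D)\leq M$, they also show that $G/M$ is a $p'$-group. This proves the claim.

By Condition \ref{cond} there is $0\neq z_1\in\cN(b_1)$ fixed by $N_G(L_1)$. Let $z_i\in\cN(b_i)$ be its conjugates, and put $z=z_1+\dots+z_t\in Z(kG)$. For $y\in L_i$, a Sylow $p$-subgroup of $C_G(y)$ lies in $N$, and it has a Sylow $p$-subgroup of $C_{L_i}(y)$ as a direct factor. Hence $z\in\cN(G)$.

By Lemma \ref{lem:sub}(iii), each $z_ie_b$ is non-zero. These elements are supported on disjoint sets of $p$-sections of $N$, so $ze_b\neq0$. The same lemma gives $ze_B\neq0$. But $ze_B\in\cN(B)$ by Proposition \ref{pro:bound}, a contradiction.
\end{proof}

\section{Groups of Lie type in non-defining characteristic}\label{sec:Lie}

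Let $\bG$ be a simple, simply connected algebraic group with a Frobenius endomorphism $F$ over $\mathbb F_q$, where $p\nmid q$. Put $G=\bG^F$ and $Z=O_p(Z(G))$. We count ${}^3D_4$ among the exceptional types. Our general references are \cite{CE04,GM20}.

Let $e$ be the order of $q$ modulo $p$, or modulo $4$ if $p=2$. When $e\leq2$, put $\epsilon=(-1)^{e-1}$ and $m=(q-\epsilon)_p$, so that $m\geq3$.

The cocharacter lattice $Y$ of an $F$-stable maximal torus carries the Weyl-invariant form for which short coroots have norm $(\gamma,\gamma)=2$. On it, $F$ acts as $q\phi$ for an isometry $\phi$. For $e\leq2$, call a cocharacter $\gamma$ \emph{adapted} if $F\gamma=\epsilon q\gamma$. Then $u_\gamma=\gamma(\zeta)$ lies in $G$, where $\zeta$ is a root of unity of order $m$.

Centralisers of semisimple elements of $\bG$ are connected. So a Schur $p$-element $u$ lies in the centre of $[C_{\bG}(u),C_{\bG}(u)]$. In exceptional types it therefore has order at most $p$ if $p$ is odd, and at most $8$ if $p=2$. (The subgroup $A_8$ of $E_8$ has centre of order $3$.)

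\begin{lem}\label{lem:norm}
Let $\gamma$ be adapted with $m\nmid(\gamma,\gamma)$. Assume that $Z$ is cyclic or that $\gamma$ is a short coroot. Then $u_\gamma Z$ is non-Schur in $G/Z$.
\end{lem}

\begin{proof}
Let $u=u_\gamma$, $\bC=C_{\bG}(u)$ and $C=\bC^F$. Let $\bT$ be the centraliser in $\bC$ of a Sylow $\Phi_e$-torus of $\bC$ containing the image of $\gamma$. As $e\leq2$, this is a maximal torus. Identify $\bT^F$ with $Y/(F-1)Y$, so that the point represented by $x\in Y\otimes\mathbb Q$ corresponds to $(F-1)x$. The formula
\[\theta(y)=\exp\bigl(2\pi i(\gamma,y)/m\bigr)\]
defines a character of $\bT^F$, because $(\gamma,Fy)=\epsilon q(\gamma,y)$.

The element $u$ is represented by $\gamma/m$, and $(\epsilon q-1)/m$ is prime to $p$. So $\theta(u)\neq1$. An element of $Z$ is represented by some $x$ with $(x,Y)\subseteq\mathbb Z$, so $\theta$ is trivial on $Z$. If $\alpha$ is a root of $\bC$, then $m$ divides $\langle\alpha,\gamma\rangle$ and hence $(\gamma,\alpha^\vee)$. By \cite[1.23]{DL76}, $\theta$ therefore extends uniquely to a linear character $\hat\theta$ of $C$ that is trivial on the image of the rational points of the simply connected cover of $[\bC,\bC]$.

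Let $\hat C/Z=C_{G/Z}(uZ)$. Then $\hat C/C$ embeds in $Z$, and $\hat C=CN_{\hat C}(\bT)$ by the conjugacy of Sylow $\Phi_e$-tori. An element of $N_{\hat C}(\bT)$ acts as a Weyl group element $w$ such that $(w\gamma-\gamma)/m$ represents an element of $Z$. So it fixes $\theta$, and hence $\hat\theta$.

If $Z$ is not cyclic, then $p=2$ and $\gamma=\alpha^\vee$. Here $m\geq4$ divides $\langle\alpha,w\gamma\rangle-2$, which forces $w\gamma=\pm\gamma$. So $\hat C/C$ is cyclic in all cases. Thus $\hat\theta$ extends to a linear character of $\hat C/Z$ that is non-trivial on $uZ$.
\end{proof}

Let $B$ be a block of $G$ with defect group $D$, lying in $\cE_p(G,s)$ for a semisimple $p'$-element $s\in\bG^{*F}$. It meets $\cE(G,s)$ by \cite[Thm.~9.12]{CE04}. Say that an $F$-stable maximal torus $\bT$ is \emph{attached} to $B$ if ${}^*R_{\bT}^{\bG}\chi\neq0$ for some $\chi\in\mathrm{Irr}(B)\cap\cE(G,s)$. Write $T_p$ for the Sylow $p$-subgroup of $\bT^F$.

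\begin{lem}\label{lem:tori}
\begin{enumerate}
\item[(i)] If $\bT$ is attached to $B$, then every element of $T_p$ is conjugate into $D$.
\item[(ii)] If $D\neq1$, then some attached torus has $T_p\neq1$.
\item[(iii)] Let $\bL$ be an $F$-stable Levi subgroup and $\lambda\in\cE(\bL^F,s)$. If all constituents of $R_{\bL}^{\bG}\lambda$ lie in $B$, then some attached torus lies in $\bL$ and is dual to a torus of $C^\circ_{\bL^*}(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function ${}^*R_{\bT}^{\bG}\chi$ is a non-zero combination of characters of $p'$-order. Given $u\in T_p$, it is thus non-zero at $ut$ for some $p'$-element $t$. By the character formula, $\chi(utv)\neq0$ for some unipotent $v$ commuting with $ut$. Brauer's second main theorem gives (i).

If $D\neq1$ and $\chi\in\mathrm{Irr}(B)\cap\cE(G,s)$, then $\chi(u)\neq0$ for some $p$-element $u\neq1$. The characteristic function of the class of $u$ is a combination of Deligne--Lusztig characters of tori containing $u$. This gives (ii).

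Lusztig induction commutes with uniform projection \cite[\S3.3]{GM20}, and $R_{\bL}^{\bG}\lambda$ has non-zero degree. Its uniform projection is therefore a non-zero combination of characters $R_{\bT}^{\bG}\theta$ with $\bT$ as in (iii). Some constituent of $R_{\bL}^{\bG}\lambda$ is not orthogonal to one of these.
\end{proof}

We need the following results on block distribution. Here $\bG$ is of exceptional type, $s$ is isolated, and $D\neq Z$.

\begin{enumerate}
\item[(B1)] There are a proper $e$-split Levi subgroup $\bL$ and an $e$-Jordan-cuspidal character $\lambda\in\cE(\bL^F,s)$ such that $B$ contains all constituents of $R_{\bL}^{\bG}\lambda$. See \cite[Thm.~A]{KM15}, and also \cite{KM13,KM23}. The pair can be chosen quasi-central, and then $\bL=\bG$ would force central defect, as $s$ is isolated.
\item[(B2)] If $p=2$, the pair can be chosen so that either $C^\circ_{\bL^*}(s)$ is a torus, or $\bG$ has type $E_7$ or $E_8$ and $\bL$ has type $E_6$ or $E_7$. See \cite{Eng00} for $s=1$, and the tables for the prime $2$ in \cite{KM13} for $s\neq1$.
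\end{enumerate}

\begin{pro}\label{pro:Lie}
Every block of $G/Z$ of positive defect has a non-Schur subsection.
\end{pro}

\begin{proof}
We use induction on $\dim\bG$. Let $B$ be the block of $G$ dominating the given one. By Lemma \ref{lem:sub}(i) we may assume that $D/Z$ is non-abelian, and it suffices to find an element of $D$ that is non-Schur in $G/Z$. In type $A$, let $\eta=1$ for linear groups and $\eta=-1$ for unitary groups.

\emph{Step 1: classical types with $p$ odd, where $p\nmid q-\eta$ in type $A$.} Here $Z=1$. Take an attached torus with $T_p\neq1$. Then $T_p$ is identified with the Sylow $p$-subgroup of a maximal torus of the corresponding general linear, unitary, symplectic or special orthogonal group. That torus is a product of cyclic groups of orders $q^{n_i}\pm1$, acting on separate summands of the natural module.

Let $u\neq1$ generate the Sylow $p$-subgroup of the $i$-th factor, and let $\xi\neq1$ be an eigenvalue of $u$. Put $x=\eta q$ in type $A$ and $x=q$ otherwise. Let $f$ be the order of $x$ modulo the order of $u$. The multiplicity of $\xi$ divides $2n_i/f$. The order of $u$ is
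\[(x^{2n_i}-1)_p=(x^f-1)_p\,(2n_i/f)_p,\]
and it divides $x^f-1$. So $p\nmid2n_i/f$. The determinant on the $\xi$-eigenspace is therefore a linear character of the centraliser that is non-trivial on $u$. We conclude by Lemma \ref{lem:tori}(i).

\emph{Step 2: reduction to isolated $s$.} Suppose that $s$ is not isolated. Let $\bL$ be dual to the minimal Levi subgroup containing $C^\circ_{\bG^*}(s)$. By \cite[Thm.~7.7]{BDR17}, $B$ has the same defect group and fusion system as a block of a group $N$ containing $\bL^F$ as a normal subgroup of $p'$-index. We use this theorem only when $N/\bL^F$ is cyclic, which holds in all cases left by Step 1. By Lemma \ref{lem:sub}(iii), it suffices to treat a block of $\bL^F/Z$ with defect group $D/Z$.

Let $K=Z[\bL,\bL]^F$. An element of $D\setminus K$ is non-Schur in $\bL^F/Z$. So assume that $D\leq K$. By Lemma \ref{lem:sub}(iii) we may pass to a block of $K/Z$. The group $K/O_p(Z(K))$ is a direct product of groups to which induction applies. Its dominated block has positive defect, as $D/Z$ is non-abelian. One factor therefore supplies a non-Schur subsection, and Lemma \ref{lem:sub}(ii) applies. From now on $s$ is isolated.

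\emph{Step 3: principal blocks with $e\leq2$, and the remaining classical groups.} A long root subgroup $\SL_2(q)$ provides an adapted short coroot. So Lemma \ref{lem:norm} settles the principal block when $e\leq2$.

In the remaining classical cases, either $p=2$, or $\bG$ has type $A$ and $p\mid q-\eta$. In both cases $e\leq2$, the only isolated $p'$-element is $s=1$, and the only unipotent block is the principal one (see \cite{FS82} and \cite[Thm.~21.14]{CE04}). From now on $\bG$ is exceptional, so $Z$ is cyclic.

\emph{Step 4: $e\geq3$.} Here $p\geq5$ and $Z=1$. Let $z$ be a Schur element of order $p$. It lies in the centre of the product of the components of type $A_{p-1}$ of its centraliser. On the centre of an $F$-stable component, $F$ acts as $\pm q\not\equiv1\pmod p$. So there are two such components, interchanged by $F$. This forces $G=E_8(q)$, $p=5$, $e=4$ and $C_G(z)\cong\SU_5(q^2)$.

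Apply this to an element $z\in Z(D)\cap D'$ of order $p$. Then $D$ is a non-abelian defect group of $\SU_5(q^2)$. By \cite{FS82} it is a Sylow subgroup of that group, and hence of $G$. So $D$ contains a conjugate of an element of order $5$ in a Levi subgroup $\SL_4(q)$. The centraliser of this element contains a subgroup of type $D_5$. It is not of type $2A_4$, so the element is non-Schur.

\emph{Step 5: $p$ odd and $e\leq2$.} Take $\bL$ as in (B1) and an attached torus $\bT\leq\bL$. Since $\bL$ is proper, $\bT$ has a non-zero adapted cocharacter.

Suppose that $G=G_2(q)$ and $p=3$. A Sylow $3$-subgroup lies in $\SL_3(q)$ or $\SU_3(q)$. The non-cyclic group $D$ contains an element of order $3$ that is not central there. Its centraliser in $\bG$ has semisimple type $A_1$, so it is non-Schur.

Suppose that $Z\neq1$. Then $\bG$ has type $E_6$, $p=3$, and $s$ is trivial or has centraliser of type $A_5A_1$. The Sylow $\Phi_e$-tori of $\bG$ are maximal tori, and $\bL$ is either one of them or has type $D_4$. Accordingly $Z^\circ(\bL)$ has an adapted cocharacter of norm $2$ or $4$. Apply Lemmas \ref{lem:norm} and \ref{lem:tori}(i).

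In the other cases put $\Lambda=Y(\bT)\otimes\mathbb Z_p$ and $w=\epsilon\phi$. The discriminant group of $\Lambda$ is trivial, unless $\bG$ has type $E_6$ and $p=3$. In that case $w$ acts on it as $-1$, because $Z=1$. If $T_p\cong\Lambda/(F-1)\Lambda$ has an element of order $p^2$, that element is non-Schur and we are done.

Otherwise $p(F-1)^{-1}$ preserves $\Lambda$. Its eigenvalues are $p/(\epsilon q\xi-1)$, for the eigenvalues $\xi$ of $w$. This is a unit for $\xi=1$, since it is integral and $p\mid\epsilon q-1$. It is a non-unit for $\xi\neq1$, since $p$ is odd. By Fitting's lemma, the non-zero lattice $\Lambda^w$ is an orthogonal direct summand of $\Lambda$. As $w$ acts trivially on its discriminant group, $\Lambda^w$ is unimodular. Hence $Y(\bT)$ contains an adapted $\gamma$ of norm prime to $p$, and Lemma \ref{lem:norm} applies.

\emph{Step 6: $p=2$.} Take $\bL$ as in (B2) and an attached torus $\bT\leq\bL$ as in Lemma \ref{lem:tori}(iii). As $4\mid m$, it suffices to find an adapted cocharacter of $\bT$ of norm $2$ or $6$. If $\bL$ has type $E_6$ or $E_7$, then $Z^\circ(\bL)$ has one.

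So let $\bT^*=C^\circ_{\bL^*}(s)$ be a torus. By Step 3 we may assume that $s\neq1$. Then $C^\circ_{\bG^*}(s)$ has one of the types
\[A_2\subset G_2,\quad 2A_2\subset F_4,\quad 3A_2\subset E_6,\quad A_5A_2\subset E_7,\quad A_8,\ E_6A_2,\ 2A_4\subset E_8.\]
Its roots are coroots in $Y(\bT)$. Since $\bT^*$ is the centraliser in $C^\circ_{\bG^*}(s)$ of a $\Phi_e$-torus, $\epsilon\phi$ preserves a positive system of these roots. The sum of the highest roots over an $\epsilon\phi$-orbit of components is then adapted. In $F_4$ choose the component of short coroots, and in $E_6$ an orbit of odd length. This gives norm $2$ or $6$, unless two components $A_4$ are interchanged.

In that last case $C_{\bG^*}(s)^F$ has type ${}^2A_4(q^2)$, and $\epsilon\phi$ permutes the eight simple roots in two $4$-cycles. So $T_2$ has an element of order $(q^4-1)_2\geq16$, which is non-Schur.
\end{proof}

\section{Verifying the condition and proof of Theorem \ref{D}}\label{sec:ver}

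A few blocks have no non-Schur subsection. For them we use elements of mixed order.

\begin{lem}\label{lem:extra}
Let $b$ be a block of $L$ with a non-abelian defect group $D$ of order $p^3$, and let $Z(D)=\langle z\rangle$. Then Condition \ref{cond} holds for $b$ in each of the following cases:
\begin{enumerate}
\item[(i)] $b$ is principal and $C_L(z)$ is not $p$-nilpotent;
\item[(ii)] $p=3$ and $\Out(L)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $b$ has no non-Schur subsection. Let $(z,c)$ be a $b$-subsection such that $c$ has defect group $D$, and let $A_z$ be its stabiliser in $A$. We claim that $A_z$ has at least two orbits on $\IBr(c)$. In case (i), $c$ is principal and $l(c)\geq2$, so the claim is clear.

In case (ii) we must show that $l(c)\geq2$. By Lemma \ref{lem:sub}(i), $D$ has exponent $3$ and each of its elements is $\cF$-conjugate into $Z(D)$. By Alperin's fusion theorem, all four maximal subgroups $M$ of $D$ are essential. So $-1\in\Aut_{\cF}(M)$, and it extends to an element of $\Aut_{\cF}(D)$. This extension inverts $z$, and acts on $D/\langle z\rangle$ as a reflection inverting $M/\langle z\rangle$.

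Thus four distinct elements of $\Out_{\cF}(D)$ invert $z$, and the inertial quotient of $c$ has order at least $4$. Being a $3'$-subgroup of $\SL_2(3)$, it is $C_4$ or $Q_8$. By \cite{Kiy84}, a block with defect group $C_3\times C_3$ and such an inertial quotient has at least two simple modules. Applying this to $C_L(z)/\langle z\rangle$ proves the claim.

Now $A_z$ acts on $V(c)$ through a $p'$-group, and $V(c)$ is the reduction of a lattice in the permutation module on $\IBr(c)$. So $\dim V(c)^{A_z}\geq2$. The elements of $V(c)$ supported on classes of defect less than $3$ form a subspace of codimension one, because $D$ occurs exactly once as a lower defect group of $c$ for the trivial section. This subspace therefore contains an $A_z$-fixed $v\neq0$.

For $s$ in the support of $v$, the Sylow $p$-subgroups of $C_L(zs)$ are abelian, so $zs$ is non-Schur. The sum of the conjugates of $zv$ over $A/A_z$ is the required element of $\cN(b)$. It is non-zero, since the $e_c$-component of its $z$-part is $zv$.
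\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $b$ be a block of $L$ with defect group $D\neq1$, and put $S=L/Z(L)$. By \eqref{eq:zB} we are done if $b$ has a non-Schur subsection. In particular, we may assume that $D$ is non-abelian.

\emph{Alternating groups.} Let $S=\mathsf A_n$. A non-abelian group of order at most $16$ satisfies $\exp D>\exp D'$, and this settles the exceptional covers of $\mathsf A_6$ and $\mathsf A_7$. Otherwise $D$ maps onto a Sylow $p$-subgroup of $\mathsf A_{pw}$, where $w$ is the weight of the block (see \cite{Cab88} for spin blocks). This subgroup contains a $p$-cycle if $p$ is odd. If $p=2$, then $w\geq3$ and it contains an element of cycle type $(4,2)$. Both are non-Schur in $\mathsf S_n$, as projection onto the longest cycle shows.

\emph{Defining characteristic.} Let $L$ be a central quotient of a simply connected group of Lie type in characteristic $p$. Then $D$ is a Sylow subgroup \cite{Hum71}, so it contains a regular unipotent element $u$. This lies in a unique Borel subgroup, with unipotent radical $\mathbf U$ say. All $p$-elements centralising $u$ lie in $\mathbf U$, and $u\notin[\mathbf U,\mathbf U]$. So $u$ is non-Schur.

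\emph{Non-defining characteristic.} For the non-exceptional covering groups, Proposition \ref{pro:Lie} leaves only the Suzuki and Ree groups. Their Sylow $p$-subgroups are abelian, except for ${}^2F_4(q)$ with $p=3$. For $q>2$, every element of order $3$ in this group has centraliser $\SU_3(q)$ \cite{Shi75}.

Take $z\in Z(D)$ of order $3$. By \cite{FS82}, only the principal block of $\SU_3(q)$ has non-abelian defect groups. Hence $b$ is principal and $D$ is a Sylow subgroup of $\SU_3(q)$. If $|D|=27$, apply Lemma \ref{lem:extra}(i). Otherwise $D$ has an element of order $9$. Its centraliser is that of a non-central element of $\SU_3(q)$, and so has abelian Sylow $3$-subgroups. This element is non-Schur.

\emph{Sporadic groups, the Tits group, and exceptional covering groups.} Suppose first that $D$ is a Sylow subgroup. It suffices to find a non-Schur $p$-element in $S$.
\begin{itemize}
\item For the exceptional covers of groups of Lie type, $p$ is not the defining characteristic. Proposition \ref{pro:Lie}, applied to the principal block, gives such an element.
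\item For sporadic $S$ one exists by \cite{FJL93}, unless $(S,p)$ is $(Ru,3)$, $(J_4,3)$ or $(Th,5)$.
\item In the Tits group the elements of order $16$ are self-centralising, and the Sylow subgroups for $p\geq5$ are abelian.
\end{itemize}
Four pairs remain, each with $|D|=p^3$. For $Ru$ and $J_4$ we use Lemma \ref{lem:extra}(ii). In $Th$ and in the Tits group, $C_L(z)$ is $5^{1+2}{:}\SL_2(3)$ and $3^{1+2}{:}4$ respectively \cite{Atlas}. These groups have a single $p$-block and are not $p$-nilpotent. So $b$ is principal and Lemma \ref{lem:extra}(i) applies.

Finally, suppose that $D$ is not a Sylow subgroup. We use the following bounds on the blocks of non-maximal defect of these groups. They are read from the character tables in \cite{Atlas}; for the $2$-blocks of the sporadic simple groups see \cite{Lan78}.
\begin{itemize}
\item If $p\geq5$, the defect is at most $2$.
\item If $p=3$, the defect is at most $3$, and it is at most $2$ unless $\Out(L)=1$.
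\item If $p=2$, the defect is at most $4$, except for one block of $Ly$ whose defect group is a Sylow $2$-subgroup of $2.\mathsf A_8$.
\end{itemize}
For odd $p$ we conclude by Lemma \ref{lem:extra}(ii). A Sylow $2$-subgroup of $2.\mathsf A_8$ has exponent $8$, and its derived subgroup has exponent at most $4$. So for $p=2$ we always have $\exp D>\exp D'$, and Lemma \ref{lem:sub}(i) applies.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{A}]
Restriction embeds $\HH^*(B)$ in $H^*(D,B)$. This is a finitely generated module over $H^*(D,k)$, which has Krull dimension $r$ \cite{Qui71}. The upper bound follows.

By Theorems \ref{C} and \ref{D}, every block of positive defect has $\nu>0$. Applying this to $B$, Theorem \ref{B} gives $\HH^n(B)\neq0$ for every $n\geq1$. Now let $(E,b)$ be a $B$-Brauer pair with $E$ elementary abelian of rank $r$. The block $b$ has positive defect, since its defect groups contain $E$. So $\nu(b)>0$, and Theorem \ref{thm:growth} gives $\dim\HH^n(B)\geq\kappa n^{r-1}$ for all large $n$. The remaining finitely many degrees are non-zero, so a smaller positive constant works for every $n\geq1$.
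\end{proof}

\end{document}
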